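\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Explicit $T$-numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about the approximation of real numbers by algebraic numbers. It gives closed formulas for $T$-numbers and computes their exponents of approximation. Section~\ref{s:class} recalls Mahler's classification and states the problems, and Section~\ref{s:known} reviews earlier work on them. The plan and the main results are in Section~\ref{s:plan}, and examples are listed in Section~\ref{s:ex}.

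\subsection{Mahler's classification}\label{s:class}

A transcendental number is not a root of any non-zero integer polynomial, but such a polynomial can be very small there. Mahler \cite{Ma} sorted the transcendental numbers by comparing this smallness with the size of the coefficients. Koksma \cite{Kok} did the same with the distance to algebraic numbers.

The \emph{height} $H(P)$ of a polynomial is the largest absolute value of its coefficients. The height $H(\alpha)$ of an algebraic number is that of its minimal polynomial over $\Z$. Let $\xi$ be a transcendental real number and let $n\ge1$. We write $w_n(\xi)$ for the supremum of the $w$ such that
\[|P(\xi)|\le H(P)^{-w}\]
for infinitely many $P\in\Z[x]$ of degree at most $n$. We write $w_n^*(\xi)$ for the supremum of the $w$ such that
\[|\xi-\alpha|\le H(\alpha)^{-w-1}\]
for infinitely many algebraic $\alpha$ of degree at most $n$. The box principle gives $w_n(\xi)\ge n$.

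\begin{definition}
The number $\xi$ is
\begin{itemize}
\item an \emph{$S$-number} if the sequence $w_n(\xi)/n$ is bounded;
\item a \emph{$T$-number} if this sequence is unbounded and all its terms are finite;
\item a \emph{$U$-number} if one of its terms is infinite.
\end{itemize}
The \emph{type} of a $T$-number is $\limsup_{n\to\infty}\log w_n(\xi)/\log n\in[1,+\infty]$.
\end{definition}

Two of these classes have familiar members. Almost every real number is an $S$-number, and so is $e$. Liouville's constant $\sum 10^{-j!}$ is a $U$-number, and LeVeque \cite{Le} wrote down, for each $n$, a number whose first infinite exponent is $w_n$. The third class was not known to be non-empty until 1968, and the proofs of this fact do not exhibit a number. To our knowledge the following two problems have remained open.

\begin{problem}\label{p:one}
Give an explicit example of a $T$-number.
\end{problem}

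\begin{problem}\label{p:two}
For each $\tau\in[1,+\infty]$, give an explicit $T$-number of type $\tau$, and determine its exponents $w_n$ and $w_n^*$.
\end{problem}

By \emph{explicit} we mean given by a closed formula, as Liouville's constant is, with no selection process and no unspecified constant. The book \cite{Bu} is a general reference for the subject, especially Chapters 3 and 7.

\subsection{Earlier results towards Problems \ref{p:one} and \ref{p:two}}\label{s:known}

\subsubsection{The results of Schmidt}

The existence of $T$-numbers was established in \cite{Sc1} and made more precise in \cite{Sc2}.

\begin{theorem}[Schmidt, 1968--1971]\label{t:schmidt}
For every $\tau\in[3,+\infty]$ there is a $T$-number of type $\tau$.
\end{theorem}

Schmidt's number is the limit of a sequence of algebraic numbers in which every degree occurs infinitely often. This gives lower bounds for the exponents, and we keep this scheme. The difficulty is to exclude all other good approximations. Schmidt does so by selecting each term of the sequence through a counting argument. The selection relies on Wirsing's extension \cite{Wi} of Roth's theorem, which is ineffective.

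\subsubsection{The results of R. C. Baker}

A refinement of the same method prescribes all the exponents, provided that they grow at least like $n^3$. We quote the result of \cite{RB} in the form given in \cite[Theorem 7.1]{Bu}.

\begin{theorem}[R. C. Baker, 1976]\label{t:baker}
Let $(w_n)$ and $(w_n^*)$ be non-decreasing sequences such that, for all $n\ge1$,
\[w_n^*\le w_n\le w_n^*+\frac{n-1}{n}\qquad\text{and}\qquad w_n>n^3+2n^2+5n+1.\]
Then there is a real number $\xi$ with $w_n(\xi)=w_n$ and $w_n^*(\xi)=w_n^*$ for all $n$.
\end{theorem}

Bugeaud \cite{Bu2} adapted the construction to obtain larger values of $w_n-w_n^*$. None of these proofs gives a formula for $\xi$.

\subsubsection{Results on explicit numbers}

A. Baker \cite{AB}, and later Adamczewski and Bugeaud \cite{AdB}, showed that many explicit transcendental numbers are not $U$-numbers. Their criteria do not distinguish between the classes $S$ and $T$. For Laurent series over a finite field, Ooto \cite{Oo} constructed $T$-numbers from algebraic series that are peculiar to positive characteristic.

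\subsection{Plan and main results}\label{s:plan}

\subsubsection*{Section \ref{s:tools}}

We collect two tools. The first bounds the order of vanishing of a polynomial along a solution of a linear differential equation. The second turns a bound of this kind into a lower bound for values of integer polynomials.

\subsubsection*{Section \ref{s:main}}

We prove the theorem below. For $j\ge1$, let $m_j$ be the integer such that $j/2^{m_j-1}$ is an odd integer. The sequence $(m_j)=(1,2,1,3,1,2,1,4,\dots)$ takes each positive integer value infinitely often.

\begin{theorem}\label{t:main}
Let $b\ge2$ be an integer and let $1\le\lambda_1\le\lambda_2\le\cdots$ be real numbers. Put
\begin{equation}\label{e:xi}
\theta_j=\left\lfloor\frac{j^2}{m_j\lambda_{m_j}}\right\rfloor+\frac1{m_j}
\qquad\text{and}\qquad
\xi=\sum_{j=1}^\infty\ \sum_{k=0}^{j^2-1}\binom{\theta_j+k-1}{k}\,b^{-(j+k)(j-1)!}.
\end{equation}
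Then $\xi$ is transcendental, and for every $n\ge1$,
\[\lambda_n-1\le w_n^*(\xi)\le w_n(\xi)\le\max(\lambda_n,10n)-1.\]
In particular, $w_n(\xi)=w_n^*(\xi)=\lambda_n-1$ whenever $\lambda_n\ge10n$.
\end{theorem}

The choice $b=10$ and $\lambda_n=n^2$ solves Problem~\ref{p:one}.

\begin{corollary}
With $\theta_j=\lfloor j^2/m_j^3\rfloor+1/m_j$, the number
\[\sum_{j=1}^\infty\ \sum_{k=0}^{j^2-1}\binom{\theta_j+k-1}{k}\,10^{-(j+k)(j-1)!}=0.110541730727\ldots\]
is a $T$-number. Its exponents are $w_n=w_n^*=n^2-1$ for all $n\ge10$.
\end{corollary}

The proof is elementary and effective, and it uses no theorem of Roth type. It also needs only linear growth of the prescribed exponents, where Theorem~\ref{t:baker} needs cubic growth.

\subsection{Examples of every type}\label{s:ex}

Table~\ref{tab} lists some cases of Theorem~\ref{t:main} in which $\lambda_n\ge10n$ for all $n$. Its last three rows solve Problem~\ref{p:two}. They include the types in $[1,3)$, which Theorems~\ref{t:schmidt} and~\ref{t:baker} do not reach.

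\begin{table}[h]
\centering
\begin{tabular}{c||c|c}
$\lambda_n$ & $w_n(\xi)=w_n^*(\xi)$ for all $n\ge1$ & class of $\xi$\\
\hline\hline
$cn$, with $c\ge10$ & $cn-1$ & $S$-number\\
\hline
$10n(1+\log n)$ & $10n(1+\log n)-1$ & $T$-number of type $1$\\
\hline
$10n^\tau$, with $1<\tau<\infty$ & $10n^\tau-1$ & $T$-number of type $\tau$\\
\hline
$10^n$ & $10^n-1$ & $T$-number of type $+\infty$
\end{tabular}
\caption{Some of the numbers \eqref{e:xi}}\label{tab}
\end{table}

\begin{remark}
When $\lambda_n<10n$, the theorem gives only bounds for $w_n(\xi)$. We do not know whether $w_n(\xi)=\max(\lambda_n-1,n)$ in that range.
\end{remark}

\section{Some tools}\label{s:tools}

Section~\ref{s:heights} recalls two standard facts. Section~\ref{s:ode} deals with power series, and Section~\ref{s:transfer} passes from power series to numbers.

\subsection{On heights and exponents}\label{s:heights}

The following facts are proved in \cite[Chapter 3 and Appendix A]{Bu}.

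\begin{proposition}\label{p:standard}
Let $n\ge1$.
\begin{enumerate}
\item[(i)] Every transcendental real number $\xi$ satisfies $w_n^*(\xi)\le w_n(\xi)$.
\item[(ii)] If $\alpha$ is a root of a non-zero $P\in\Z[x]$ of degree at most $n$, then $H(\alpha)\le2^n\sqrt{n+1}\,H(P)$.
\end{enumerate}
\end{proposition}

\subsection{Vanishing along a solution of a differential equation}\label{s:ode}

We write $\ord$ for the order of vanishing at $z=0$, with $\ord0=+\infty$, and we put $\delta=z\,\frac{d}{dz}$. By the \emph{roots} of $P\in\C[z,x]$ we mean its roots, as a polynomial in $x$, in the field of Puiseux series in $z$ over $\C$. This field is algebraically closed, and the kernel of $\delta$ on it is $\C$. So a linear differential operator of order $r$ has a kernel of dimension at most $r$ in it.

The next lemma is Kolchin's argument \cite{Kol} for rational approximations, carried out for algebraic approximations. We need the bound to be linear in $n$.

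\begin{lemma}\label{l:kolchin}
Let $\cL=\ell_3\delta^3+\ell_2\delta^2+\ell_1\delta+\ell_0$, where the $\ell_i\in\C[z]$ have degree at most $d$. Let $\Theta\in\C[[z]]$ satisfy $\cL\Theta=0$. Let $P\in\C[z,x]$ be irreducible, with $\deg_xP=n\ge1$ and $\deg_zP=h$. Then either $\cL\beta=0$ for every root $\beta$ of $P$, or
\[\ord P(z,\Theta)\le10nh+nd.\]
\end{lemma}

\begin{proof}
Write $P_z$ and $P_x$ for the partial derivatives of $P$. Consider the derivation $\nabla=zP_x\partial_z-zP_z\partial_x$ of $\C[z,x]$, and define
\[Q_1=-zP_z,\qquad Q_{i+1}=P_x\,\nabla Q_i-(2i-1)\,Q_i\,\nabla P_x.\]
By induction, $\deg_zQ_i\le(2i-1)h$ and $\deg_xQ_i\le(2i-1)n$. Hence the polynomial
\[G=\ell_3Q_3+\ell_2Q_2P_x^2+\ell_1Q_1P_x^4+\ell_0\,xP_x^5\]
satisfies $\deg_zG\le5h+d$ and $\deg_xG\le5n$.

Let $y$ be an element of a commutative $\C[z]$-algebra to which $\delta$ extends as a derivation, and suppose that $P(z,y)=0$. In this paragraph all polynomials are evaluated at $(z,y)$. Differentiating gives $P_x\,\delta y=Q_1$. It follows that $P_x\,\delta Q=\nabla Q$ for every polynomial $Q$. If $P_x^{2i-1}\delta^iy=Q_i$, then applying $\delta$ and multiplying by $P_x^2$ gives
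\[(2i-1)\,Q_i\,\nabla P_x+P_x^{2i+1}\delta^{i+1}y=P_x\,\nabla Q_i.\]
So $P_x^{2i-1}\delta^iy=Q_i$ for all $i\ge1$, and therefore
\begin{equation}\label{e:G}
G(z,y)=P_x(z,y)^5\,\cL y.
\end{equation}

Suppose that $P$ divides $G$. Every root $\beta$ of $P$ is simple, so \eqref{e:G} gives $\cL\beta=0$.

Suppose that $P$ does not divide $G$. The resultant of $P$ and $G$ with respect to $x$ is then a non-zero element of $\C[z]$. It lies in the ideal $(P,G)$, and its degree is at most $5nh+n(5h+d)$. Let $K$ be an integer with $0\le K\le\ord P(z,\Theta)$. The ideal $(z^K)$ is stable under $\delta$, so we may apply \eqref{e:G} to $\Theta$ in $\C[[z]]/(z^K)$. Thus $z^K$ divides $G(z,\Theta)$ as well as $P(z,\Theta)$, and so it divides the resultant. This gives $K\le10nh+nd$.
\end{proof}

\subsection{From power series to numbers}\label{s:transfer}

The following lemma is a form of the classical method of simultaneous Pad\'e approximants, due to Hermite, Siegel \cite{Si} and Mahler \cite{Ma}. Crude estimates are enough, because the point of evaluation will be extremely small. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients, and $[z^k]F$ denotes the coefficient of $z^k$ in $F$.

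\begin{lemma}\label{l:transfer}
Let $n\ge1$ and $K>h\ge0$ be integers, and let $\Phi\in\Z[z]$ have length at most $A$, where $A\ge1$. Suppose that $\ord Q(z,\Phi)<K$ for every non-zero $Q\in\Q[z,x]$ with $\deg_zQ\le h$ and $\deg_xQ\le n$. Let $M$ be an integer such that
\begin{equation}\label{e:M}
M\ge2(n+1)(KA^n)^{K+1}.
\end{equation}
Then every non-zero $P\in\Z[x]$ of degree at most $n$ and height at most $M^h$ satisfies
\[|P(\Phi(1/M))|\ge M^{h-K}.\]
\end{lemma}

\begin{proof}
Put $B=(KA^n)^{K+1}$ and $e=K-1-h$. Consider the matrix with entries $[z^k](z^a\Phi^l)$, whose rows are indexed by $0\le k<K$ and whose columns are indexed by the pairs $(a,l)$ with $0\le a\le h$ and $0\le l\le n$. Its entries are integers of absolute value at most $A^n$, and its columns are independent by hypothesis. Choose a non-zero maximal minor $\Delta$. By Cramer's rule there are, for each $i\in\{0,\dots,n\}$, integers $u_{i,0},\dots,u_{i,K-1}$ such that
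\[\sum_{k=0}^{K-1}u_{i,k}\,[z^k](z^a\Phi^l)=\begin{cases}\Delta&\text{if }(a,l)=(h,i),\\0&\text{otherwise.}\end{cases}\]
Both $|\Delta|$ and the $|u_{i,k}|$ are at most $(KA^n)^K$.

Put $U_i=\sum_ku_{i,k}z^{K-1-k}$. The sum above equals $[z^{K-1-a}](U_i\Phi^l)$. So we can write
\[U_i\Phi^l=S_{i,l}+z^KE_{i,l}\qquad\text{with }S_{i,l},E_{i,l}\in\Z[z],\quad\deg S_{i,l}\le e,\]
where $[z^e]S_{i,l}$ is $\Delta$ for $l=i$ and $0$ for $l\ne i$. The polynomials $U_i$ and $E_{i,l}$ have length at most $B$.

Write $P=\sum_lp_lx^l$. After dividing by their greatest common divisor, we may assume that the $p_l$ are coprime. The numbers
\[I_i=M^e\sum_{l=0}^np_l\,S_{i,l}(1/M)\]
are integers, and $I_i\equiv\Delta p_i\pmod M$. If they all vanished, then $M$ would divide $\Delta$, which is impossible because $0<|\Delta|<M$. Fix $i$ with $I_i\ne0$. We have
\[M^e\,U_i(1/M)\,P(\Phi(1/M))=I_i+M^{-h-1}\sum_{l=0}^np_l\,E_{i,l}(1/M).\]
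The last term has absolute value at most $(n+1)B/M\le1/2$. Hence
\[|P(\Phi(1/M))|\ge\frac1{2BM^e}\ge M^{-e-1}=M^{h-K}.\qedhere\]
\end{proof}

\section{Real numbers with prescribed exponents}\label{s:main}

This section proves Theorem~\ref{t:main}. In Section~\ref{s:constr} we describe the structure of $\xi$, state the intermediate results and deduce the theorem from them. These results are proved in Section~\ref{s:proofs}.

We fix $b$, the sequence $(\lambda_m)$ and an integer $n\ge1$, and we put
\[\Lambda=\max(\lambda_n,10n).\]
Implied constants, and the meaning of ``large enough'', depend only on these data.

\subsection{Construction of the approximations}\label{s:constr}

For $j\ge1$ and $k\ge0$, put $c_{j,k}=\binom{\theta_j+k-1}{k}$, and define
\[f_j(z)=\frac{z^j}{(1-z)^{\theta_j}}=\sum_{k=0}^\infty c_{j,k}z^{j+k},\qquad R_j(z)=\sum_{k=0}^{j^2-1}c_{j,k}z^{j+k}.\]
Put also
\[M_j=b^{(j-1)!}\qquad\text{and}\qquad r_j=\sum_{i=1}^{j-1}R_i(1/M_i).\]
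Then $M_{j+1}=M_j^j$ and $\xi=\lim r_j$. Thus $\xi$ is obtained from Liouville's series $\sum b^{-j!}$ by filling each gap with the beginning of a binomial series.

The positive rational number $\theta_j$ has exact denominator $m_j$, and
\begin{equation}\label{e:theta}
\frac{j^2}{\lambda_{m_j}}-m_j\le m_j\theta_j\le\frac{j^2}{\lambda_{m_j}}+1.
\end{equation}
The first lemma shows that the coefficients are negligible compared with $M_j$. Let
\[D_j=\big((j+1)^2\big)!\;\big((j+1)!\big)^{(j+1)^2},\qquad\text{so that}\qquad\log D_j=O(j^4).\]

\begin{lemma}\label{l:size}
The following hold.
\begin{enumerate}
\item[(i)] For all $j$ and $k$, we have $0<c_{j,k}\le(j^2+1)^k$.
\item[(ii)] We have $D_jR_i\in\Z[z]$ for $i\le j+1$, and $D_jM_j^j\,r_j\in\Z$.
\item[(iii)] The series \eqref{e:xi} converges, and $0<\xi-r_j\le4b^{-j!}$ for $j$ large enough.
\end{enumerate}
\end{lemma}

If the $j$-th binomial series is not truncated, we obtain the algebraic number
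\[\alpha_j=r_j+f_j(1/M_j).\]
The denominator of $\theta_j$ controls its degree, and the numerator controls its height.

\begin{lemma}\label{l:approx}
Let $j$ be large enough, with $m_j=n$. Then $\alpha_j$ has degree at most $n$, and
\[H(\alpha_j)\le M_j^{\,j^2/\lambda_n+2nj},\qquad|\xi-\alpha_j|\le M_j^{-j^2}.\]
\end{lemma}

To exclude better approximations, we treat two consecutive blocks as a single power series,
\[\Theta_j(z)=R_j(z)+g_j(z),\qquad\text{where }g_j(z)=f_{j+1}(z^j).\]
Let $V_j$ be the complex vector space spanned by $f_j$, $R_j$ and $g_j$.

\begin{lemma}\label{l:ode}
Let $j\ge2$. The space $V_j$ has dimension $3$, and each of its non-zero elements has order at most $j^2+j+1$. It is the kernel of an operator $\cL_j=\sum_{i=0}^3\ell_i\delta^i$ whose coefficients $\ell_i\in\C[z]$ have degree at most $4j$.
\end{lemma}

\begin{remark}
The method rests on this degree bound. The series $\Theta_j$ passes from one block to the next at the exponent $j^2+j$, yet its differential equation has degree only $O(j)$. The change of block therefore has a negligible effect on polynomials whose degree in $z$ is much larger than $j$.
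\end{remark}

Combining Lemmas~\ref{l:kolchin} and~\ref{l:ode} gives the analogue for power series of the upper bound that we want.

\begin{proposition}\label{p:zero}
Let $j$ be large enough. Every non-zero $P\in\C[z,x]$ with $\deg_xP\le n$ and $\deg_zP\le2j^{5/2}$ satisfies
\[\ord P(z,\Theta_j)\le\Lambda\deg_zP+4n^2j.\]
\end{proposition}

Lemma~\ref{l:transfer} converts this into a transcendence measure.

\begin{proposition}\label{p:measure}
Every $P\in\Z[x]$ of degree at most $n$ whose height $H$ is large enough satisfies
\[|P(\xi)|\ge H^{-(\Lambda-1)-(\log\log H)^{-1/3}}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\xi$ were a root of a non-zero integer polynomial of degree at most $n$, the large integer multiples of this polynomial would contradict Proposition~\ref{p:measure}. Since $n$ is arbitrary, $\xi$ is transcendental. The same proposition gives $w_n(\xi)\le\Lambda-1$.

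There are infinitely many $j$ with $m_j=n$. The corresponding $\alpha_j$ tend to $\xi$ and differ from it, so they take infinitely many values. For each $\lambda$ with $0<\lambda<\lambda_n$, Lemma~\ref{l:approx} gives $|\xi-\alpha_j|\le H(\alpha_j)^{-\lambda}$ for all but finitely many of these $j$. Hence $w_n^*(\xi)\ge\lambda_n-1$. Proposition~\ref{p:standard}(i) gives the remaining inequality.
\end{proof}

\subsection{The proofs}\label{s:proofs}

We use repeatedly that $\log M_j=(j-1)!\,\log b$ grows faster than any power of $j$. We begin with the estimates on the coefficients.

\begin{proof}[Proof of Lemma \ref{l:size}]
(i) The number $c_{j,k}$ is the product of the $k$ factors $(\theta_j+l-1)/l$ with $1\le l\le k$. Each of them is positive and at most $\max(\theta_j,1)\le j^2+1$.

(ii) The same product shows that $m_i^k\,k!\,c_{i,k}$ is an integer. If $i\le j+1$ and $k<i^2$, then $m_i^k\,k!$ divides $D_j$, because $m_i\le i$. For $i<j$, the exponents $(i+k)(i-1)!$ that occur in $R_i(1/M_i)$ are less than $(i+1)!\le j!$. Since $M_j^j=b^{j!}$, the second assertion follows.

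(iii) For $i$ large enough we have $(i^2+1)/M_i\le1/2$, so $0<R_i(1/M_i)\le2b^{-i!}$ by (i). It remains to sum over $i\ge j$.
\end{proof}

Next we estimate the quality of the approximations $\alpha_j$.

\begin{proof}[Proof of Lemma \ref{l:approx}]
Write $M=M_j$ and $a=n\theta_j$. By \eqref{e:theta}, the integer $a$ is at most $j^2/\lambda_n+1$. We have $M^j(\alpha_j-r_j)=(M/(M-1))^{a/n}$, so $\alpha_j$ is a root of
\[(M-1)^a\,\big(D_jM^jx-D_jM^jr_j\big)^n-D_j^nM^a.\]
This polynomial has degree $n$ and integer coefficients. Its height is at most $2(1+\xi)^nD_j^nM^{a+nj}$. Proposition~\ref{p:standard}(ii) now gives the bound for $H(\alpha_j)$.

The number $\xi-\alpha_j$ is the difference of the two positive numbers
\[\xi-r_{j+1}\le4M^{-j^2-j}\qquad\text{and}\qquad(f_j-R_j)(1/M)\le2(j^2+1)^{j^2}M^{-j^2-j}.\]
Each of them is at most $M^{-j^2}$ when $j$ is large enough.
\end{proof}

In the next two proofs we write $f,R,g,\Theta,V$ for $f_j,R_j,g_j,\Theta_j,V_j$. We also put $\theta=\theta_j$, $\theta'=\theta_{j+1}$, $c_k=c_{j,k}$ and $N=j^2+j$. Thus $R$ has degree $N-1$, and $g=z^N(1-z^j)^{-\theta'}$.

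\begin{proof}[Proof of Lemma \ref{l:ode}]
Since $j\ge2$, we have $g=z^N+O(z^{N+2})$. As the $c_k$ are non-zero, the series $f$, $g$ and $f-R-c_{j^2}\,g$ have orders $j$, $N$ and $N+1$. They span $V$, which proves the first two assertions.

The operator $\mathcal A=(1-z)(\delta-j)-\theta z$ annihilates $f$, and
\[\mathcal A\,z^{j+k}=k\,z^{j+k}-(k+\theta)\,z^{j+k+1}.\]
Since $(k+\theta)c_k=(k+1)c_{k+1}$, the sum defining $\mathcal AR$ telescopes to $-j^2c_{j^2}z^N$. So the operator $\mathcal B=(\delta-N)\circ\mathcal A$ annihilates both $f$ and $R$. It has order $2$, and its coefficients have degree at most $1$.

For a polynomial $W$ and a real number $\sigma$, we have
\begin{equation}\label{e:der}
\delta\big(Wz^N(1-z^j)^{-\sigma}\big)=\big((\delta W+NW)(1-z^j)+\sigma jz^jW\big)\,z^N(1-z^j)^{-\sigma-1}.
\end{equation}
It follows that $u=\mathcal Bg$ has the form $Uz^N(1-z^j)^{-\theta'-2}$, where $U$ is a polynomial of degree at most $2j+1$. We have $U\ne0$, because an operator of order $2$ cannot annihilate $V$. By \eqref{e:der} again, $(1-z^j)U\,\delta u=U_1u$ for some polynomial $U_1$ of degree at most $3j+1$. The operator
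\[\cL_j=\big((1-z^j)U\delta-U_1\big)\circ\mathcal B\]
has order $3$ and annihilates $V$, so its kernel is $V$. Its coefficients have degree at most $3j+2\le4j$.
\end{proof}

We now prove the estimate for power series. Lemma~\ref{l:kolchin} leaves aside only the polynomials whose roots lie in $V$, and these can be examined directly.

\begin{proof}[Proof of Proposition \ref{p:zero}]
Factor $P$ into irreducible polynomials in $\C[z,x]$. Both $\deg_zP$ and $\ord P(z,\Theta)$ are additive over the factors. A factor that does not involve $x$ has order at most its degree, and there are at most $n$ other factors, counted with multiplicity. So it is enough to prove
\begin{equation}\label{e:irr}
\ord P(z,\Theta)\le\Lambda h+4nj
\end{equation}
when $P=\sum_{i=0}^sp_i(z)x^i$ is irreducible, with $1\le s=\deg_xP\le n$ and $h=\deg_zP\le2j^{5/2}$.

We have $\Theta\in V$ and $\Lambda\ge10n$. By Lemmas~\ref{l:kolchin} and~\ref{l:ode}, inequality \eqref{e:irr} holds unless all the roots of $P$ lie in $V$. Assume that they do, and write one of them as
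\[\beta=\mu f+\nu R+\kappa g,\qquad\mu,\nu,\kappa\in\C.\]
The function $\beta$ is holomorphic in the open unit disc, and $P(z,\beta(z))=0$ there.

\medskip
\emph{Step 1: we have $\kappa=0$.} Suppose not. Let $\zeta\ne1$ be a $j$-th root of unity, and let $z$ tend radially to $\zeta$. Then $f$ and $R$ stay bounded, so $|\beta(z)|\asymp|z-\zeta|^{-\theta'}$. Each non-zero term of the sum $\sum_ip_i\beta^i=0$ has the order of magnitude of $|z-\zeta|^{\ord_\zeta p_i-i\theta'}$, where $\ord_\zeta$ is the order of vanishing at $\zeta$. The least of these exponents must occur twice. Hence $l\theta'\in\Z$ for some $l$ with $1\le l\le n$, and so $m_{j+1}\le n$. As $(\lambda_m)$ is non-decreasing, \eqref{e:theta} gives
\[\theta'\ge\frac{(j+1)^2}{n\lambda_n}-1.\]
On the other hand, $p_s\beta$ is a root of a monic polynomial over $\C[z]$, so it is bounded in the disc. Therefore $\ord_\zeta p_s\ge\theta'$ for each of the $j-1$ choices of $\zeta$, and $h\ge(j-1)\theta'$. For $j$ large enough this contradicts $h\le2j^{5/2}$.

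\medskip
\emph{Step 2: an upper bound for the order.} Put $m=m_j$. Since $f^m\in\C(z)$, the polynomial $P$ divides $(x-\nu R)^m-\mu^mf^m$ in $\C(z)[x]$. Its roots are therefore $\beta_i=\mu_if+\nu R$ for $1\le i\le s$, where the $\mu_i$ are distinct and $\mu_i^m=\mu^m$. We have $P=p_s\prod_i(x-\beta_i)$ with $\beta_i\in\C[[z]]$. As $z$ does not divide $P$, this forces $p_s(0)\ne0$.

Each $\Theta-\beta_i$ is a non-zero element of $V$, because its coordinate on $g$ is $1$. So its order is at most $N+1$. Its expansion begins with $(1-\mu_i-\nu)z^j$, so its order equals $j$ for all $i$ with at most one exception. Hence
\begin{equation}\label{e:ord}
\ord P(z,\Theta)\le N+1+(n-1)j=j^2+nj+1.
\end{equation}

\emph{Step 3: comparison with $h$.} There are three cases.
\begin{itemize}
\item Suppose that $\nu\ne0$. The identity $P(z,\beta(z))=0$ extends analytically to the negative real axis, where $|f(z)|\le|z|^j$. So $|\beta(z)|\asymp|z|^{N-1}$ as $z\to-\infty$. The complex roots of $P(z,\cdot)$ are $O(|z|^h)$, so $h\ge N-1\ge j^2$. Then \eqref{e:irr} follows from \eqref{e:ord}.

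\item Suppose that $\nu=0$ and $\mu\ne0$. Then $p_0=\pm\mu_1\cdots\mu_s\,p_s\,z^{js}(1-z)^{-s\theta}$ is a non-zero polynomial. So $s\theta$ is an integer, and $h\ge\deg p_s\ge s\theta$. In particular $m\le s\le n$, and \eqref{e:theta} gives
\[h\ge m\theta\ge\frac{j^2}{\lambda_n}-n.\]
By \eqref{e:ord}, the order is at most $\lambda_nh+n\lambda_n+nj+1$. This implies \eqref{e:irr} as soon as $j\ge\lambda_n$.

\item Suppose that $\mu=\nu=0$. Then $P$ is a constant multiple of $x$, and $\ord P(z,\Theta)=j$.\qedhere
\end{itemize}
\end{proof}

It remains to prove the transcendence measure. For a given polynomial, we choose two consecutive blocks so that the earlier blocks have negligible height and the later ones have negligible size.

\begin{proof}[Proof of Proposition \ref{p:measure}]
Let $j$ be the largest integer such that $M_j^{\,j^{3/2}}\le H$. It tends to infinity with $H$. Write $M=M_j$ and $H=M^t$. Since $M_{j+1}=M^j$, we have
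\begin{equation}\label{e:t}
j^{3/2}\le t<j(j+1)^{3/2}.
\end{equation}
Put
\[h=\lceil t\rceil+2nj\qquad\text{and}\qquad K=\lfloor\Lambda h\rfloor+4n^2j+1.\]
For $H$ large enough, $h\le2j^{5/2}$ and $h<K\le j^3$.

We apply Lemma~\ref{l:transfer} to
\[\Phi(z)=D_j\big(R_j(z)+R_{j+1}(z^j)\big),\]
which lies in $\Z[z]$ by Lemma~\ref{l:size}(ii). We have $\Phi\equiv D_j\Theta_j$ modulo $z^{j(j+1)(j+2)}$, hence modulo $z^K$. Let $Q\in\Q[z,x]$ be non-zero, with $\deg_zQ\le h$ and $\deg_xQ\le n$. Proposition~\ref{p:zero}, applied to $Q(z,D_jx)$, shows that $\ord Q(z,\Phi)<K$. By Lemma~\ref{l:size}(i), the length $A$ of $\Phi$ satisfies $\log A=O(j^4)$. So the logarithm of the right-hand side of \eqref{e:M} is $O(j^7)$, and \eqref{e:M} holds for $H$ large enough. The hypotheses of the lemma are satisfied.

The polynomial
\[P^*(x)=(D_jM^j)^n\,P(r_j+x/D_j)\]
is non-zero, and it has integer coefficients by Lemma~\ref{l:size}(ii). Its height satisfies
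\[H(P^*)\le(n+1)(1+\xi)^n(D_jM^j)^nH\le M^{2nj}H\le M^h.\]
Since $r_j+\Phi(1/M)/D_j=r_{j+2}$, Lemma~\ref{l:transfer} gives
\begin{equation}\label{e:low}
|P(r_{j+2})|\ge(D_jM^j)^{-n}M^{h-K}\ge M^{h-K-2nj}\ge M^{-(\Lambda-1)t-Cj},
\end{equation}
where $C=\Lambda(2n+1)+4n^2$.

By the mean value theorem and Lemma~\ref{l:size}(iii),
\[|P(\xi)-P(r_{j+2})|\le4n^2(1+\xi)^nH\,M^{-j(j+1)(j+2)}\le M^{t-j^3}.\]
By \eqref{e:t}, we have $\Lambda t+Cj+1\le j^3$ for $H$ large enough. So this error is at most half of the last member of \eqref{e:low}. Using $j\le t/\sqrt j$, we obtain
\[|P(\xi)|\ge M^{-(\Lambda-1)t-(C+1)j}\ge H^{-(\Lambda-1)-(C+1)/\sqrt j}.\]
Finally, \eqref{e:t} gives $\log\log H=O(j\log j)$. Hence $(C+1)/\sqrt j\le(\log\log H)^{-1/3}$ for $H$ large enough.
\end{proof}

\end{document}
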